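\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\eps}{\varepsilon}
\newcommand{\N}{{\mathbb N}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\tp}{\tilde p}
\newcommand{\hp}{\hat p}
\newcommand{\tx}{\tilde x}
\newcommand{\tf}{\tilde\varphi}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thma}{Theorem~A}
\newtheorem*{thmb}{Theorem~B}
\numberwithin{equation}{section}

\begin{document}

\title[Eremenko's conjecture and functions of finite order]{Eremenko's conjecture fails for entire functions of every finite order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Eremenko conjectured that all components of the escaping set of a transcendental entire function are unbounded. This holds for functions with a multiply connected wandering domain, for functions of finite order with bounded singular set, and for large classes of functions of small growth. The counterexample of Mart\'i-Pete, Rempe and Waterman comes with no bound on its growth. We show that no restriction on the order rescues the conjecture: for every $\rho\in[0,\infty)$ there is an entire function of order $\rho$ whose escaping set has a component consisting of one point. In particular, the escaping set of a function of order zero need not be connected.
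\end{abstract}

\maketitle

\section{Introduction}

The {\it escaping set} of a transcendental entire function $f$ is
\[
I(f)=\{z\in\C: f^n(z)\to\infty \text{ as } n\to\infty\}.
\]
Eremenko \cite{E} proved that its boundary is the Julia set $J(f)$ and that the components of $\overline{I(f)}$ are unbounded. He conjectured that the components of $I(f)$ itself are unbounded. For background on iteration we refer to~\cite{B93}.

We write $M(r,f)$ for the maximum of $|f|$ on $\{|z|=r\}$. The {\it order} of $f$ is $\limsup_{r\to\infty}\log\log M(r,f)/\log r$. Much of the work on the conjecture concerns functions of finite order. The following theorem collects some of the main positive results.

\begin{thma}
All components of $I(f)$ are unbounded in each of these cases:
\begin{itemize}
\item[(a)] $f$ has a multiply connected wandering domain \cite{RS05};
\item[(b)] $f$ has finite order and a bounded set of singular values \cite{RRRS};
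\item[(c)] $f$ is real, has only real zeros and has order less than $1/2$ \cite{RS13a,NRS};
\item[(d)] $\log\log M(r,f)<\log r/\log^j r$ for large $r$, where $\log^j$ is a fixed iterate of the logarithm \cite{RS09,RS12}.
\end{itemize}
\end{thma}

In cases (a), (c) and (d) the escaping set is even connected. In case (a) the reason is geometric. The iterates of the wandering domain contain large annuli surrounding $0$, and Bergweiler, Rippon and Stallard \cite{BRS} showed that $f$ behaves like a monomial in these annuli and carries most of each one into the next. A function of order less than $1/2$ also has large minimum modulus on many circles, by the $\cos\pi\rho$ theorem. Parts (c) and (d) suggest that these circles might always do the work of the annuli.

The general conjecture was disproved by Mart\'i-Pete, Rempe and Waterman \cite{MRW,MRW2}.

\begin{thmb}
There is a transcendental entire function $f$ for which $I(f)$ has a component consisting of a single point.
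\end{thmb}

Their proof uses Arakelyan's theorem and gives no bound on the growth of $f$. It also relies on unbounded curves in an attracting basin, and such curves do not exist when the order is less than $1/2$. As far as we know, the conjecture has remained open for functions of finite order. We show that it fails for every order.

\begin{theorem}\label{main}
Let $0\le\rho<\infty$. There is a real transcendental entire function $f$ of order $\rho$ such that $I(f)$ has a component consisting of a single point. Such components are dense in $J(f)$.
\end{theorem}

Thus the hypothesis on singular values in Theorem~A(b) and the hypothesis on zeros in Theorem~A(c) cannot be dropped. Nor can the growth condition in Theorem~A(d) be replaced by order zero. The next result shows that large annuli of monomial behaviour are not sufficient either.

\begin{theorem}\label{extra}
The function in Theorem~\ref{main} can be chosen so that
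\begin{itemize}
\item[(a)] there is a path to $\infty$ each point of which visits $\{|z|<4\}$ infinitely often under iteration;
\item[(b)] there are annuli $\{r_j<|z|<r_j^j\}$, with $r_j\to\infty$, on which $f$ is asymptotic to monomials whose degrees tend to $\infty$.
\end{itemize}
\end{theorem}

{\it Remark}\;\;Our functions grow very irregularly. The method says nothing about functions of positive lower order, and it does not locate the exact threshold between Theorem~A(d) and Theorem~\ref{main}.

The overall plan comes from \cite{MRW}. We arrange that one end of an arc escapes while the other points keep returning to a fixed disc, and we enclose the arc by non-escaping curves. We also use an idea of Rippon and Stallard \cite{RS13b}: irregular growth allows one orbit to catch up with another. Successive approximation with finitely many values held fixed goes back to Eremenko and Lyubich \cite{EL}, and the $\bar\partial$-method was used in transcendental dynamics in~\cite{EGP}.

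There are two new difficulties. First, we can afford to prescribe $f$ only on sets that lie in an annulus $\{r\le|z|\le r^{1+\eps}\}$ with $\eps$ small. We therefore compress a long arc into such an annulus, in many small steps, before acting on it. Second, the enclosing curves cannot be trapped once and for all. Longer and longer pieces of them must be brought back to a fixed disc, while they remain attached to critical orbits.

Sections 2 and 3 set up a class of polynomials and a way of perturbing them. Section~4 contains the compression, and Section~5 an approximation theorem with control of growth. In Section~6 we return arcs to a fixed disc, with or without folding them. In Section~7 we unfold them and enclose them. The theorems are proved in Section~8.

\section{Polynomials that expand a sector}

Fix $\rho$. Let $C_0$ be the absolute constant in Lemma~\ref{runge} below. Choose a multiple $m$ of $4$ with $m>\max\{\rho,C_0+130\}$, and put
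\[
k=8m,\quad L=16m,\quad d_0=20m,\quad S=\{z\ne0:|\arg z|\le \pi/(4m)\}.
\]
Let $\cP$ be the set of real polynomials $p$ of even degree such that $p(z)/z^{d_0}$ is a polynomial that is positive at $0$, $p(2)>4$, $p$ has no zeros in $S$, and
\[
\inf_{z\in S}\re\frac{zp'(z)}{p(z)}>L.
\]
These conditions are open among real polynomials of a given degree that are divisible by $z^{d_0}$. They are preserved when $p$ is multiplied by $1+(z/b)^m$, $b>0$, or by $1+Az+Bz^2$, $A\ge0$, $B>0$. Indeed, each such factor $F$ satisfies $\re(zF'/F)\ge0$ in $S$. Note that $p(x)>x^2$ for $x\ge2$.

\begin{lemma}\label{branch}
Let $p\in\cP$. There is a holomorphic branch $\varphi$ of $p^{-1}$ that maps $\C\setminus[0,\infty)$ into $S\cap\{\im z>0\}$. Extend $\varphi$ to $(0,\infty)$ as the inverse of $p|_{(0,\infty)}$. Then, with arguments in $[0,2\pi)$,
\begin{equation}\label{contr}
|\log\varphi^n(w)-\log\varphi^n(w')|\le L^{-n}|\log w-\log w'|.
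\end{equation}
\end{lemma}
\begin{proof}
The function $F(\zeta)=\log p(e^\zeta)$ is real on $\R$ and has $\re F'>L$ in the strip $|\im\zeta|\le\pi/(4m)$. Hence $|F(\zeta)-F(\zeta')|\ge L|\zeta-\zeta'|$, the sign of $\im F$ is that of $\im\zeta$, and $|\im F|>4\pi$ on the edges. So the image contains $\{0\le\im\zeta\le2\pi\}$, and we put $\varphi(w)=\exp F^{-1}(\log w)$.
\end{proof}

If $p\in\cP$ has degree $d$, its Green function $G(x)=\lim d^{-n}\log p^n(x)$ is an increasing homeomorphism from the interval of escaping positive numbers onto $(0,\infty)$. It satisfies $G\circ p=dG$ and $G(x)=\log x+O(1)$ for $x\ge2$.

For paths $\beta,\gamma$ with the same parameter interval, $\dist(\beta,\gamma)$ is the supremum of the spherical distance from $\beta(s)$ to $\gamma(s)$. We normalise the spherical distance to be at most the Euclidean one. We call $\gamma$ a {\it lift} of $\beta$ under $F$ if $F\circ\gamma=\beta$. Lifts may branch at critical points. They exist, from any preimage of the initial point, if $F$ is a non-constant polynomial. The same holds for iterates of an entire function with unbounded minimum modulus, because preimages of discs then have bounded components. An injective path has only finitely many lifts under a polynomial.

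\begin{lemma}\label{stab}
Let $p$ be a non-constant polynomial, let $n\in\N$, and let $f_j$ be entire with $f_j\to p$ locally uniformly. Let $\beta:[s_0,\infty)\to\C$ be a path to $\infty$, and suppose that $\dist(\beta_j,\beta)\to0$. If $\gamma_j$ is a lift of $\beta_j$ under $f_j^n$ and $(\gamma_j(s_0))$ is bounded, then a subsequence of $(\gamma_j)$ converges with respect to $\dist$ to a lift of $\beta$ under $p^n$.
\end{lemma}
\begin{proof}
On a compact interval the $\beta_j$ are bounded for large $j$. On a suitable large circle $|f_j^n|$ exceeds this bound, so the $\gamma_j$ are bounded on the interval too. They are equicontinuous there, since otherwise a limit of subarcs would be a non-degenerate continuum on which $p^n$ is constant. Finally, $|\gamma_j(s)|$ is large whenever $|\beta_j(s)|$ is large, uniformly in $j$. The Arzel\`a--Ascoli theorem now applies.
\end{proof}

\section{States and their successors}

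In Sections 3 to 7 we fix $\kappa\in(0,1)$ and put $\eps=\kappa/(100m)$.

A {\it configuration} is a pair $(p,E)$, where $p\in\cP$, the set $E\subset\C\setminus\R$ is finite and contains no two conjugate points, and $\deg p>d_0+4|E|$. A configuration $(\tp,\tilde E)$ is a {\it $\delta$-extension} of $(p,E)$ if $E\subset\tilde E$, $\tp'=p'$ on $E$, and
\begin{equation}\label{ext}
\max_{|z|\le1/\delta}|\tp(z)-p(z)|<\delta,\qquad \sup_{r\ge1}\,r^{-\kappa}\log\frac{M(r,\tp)}{M(r,p)}<\delta.
\end{equation}

A {\it track} for $p$ is a homeomorphism $x$ from $[0,\infty)$ onto a closed half-line of $\R$ on which $p'(y)\ne0$ and $p(y)>|y|\ge2$. Its {\it head} is $x([0,1])$. A {\it positive track}, that is, one with image $[a,\infty)$, $a\ge2$, is a track for every $p\in\cP$. The function
\[
g(s)=G(p(x(s)))
\]
increases strictly to $\infty$. A {\it state} is a quadruple $(p,E,D,x)$ consisting of a configuration, a track and a possibly empty set $D\subset E$ on which $p=x(0)$. The state is {\it short} if $g(0)\ge(1-\eps)g(1)$.

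A state $(\tp,\tilde E,\tilde D,\tx)$ is a {\it $\delta$-successor} of $(p,E,D,x)$, with {\it starting point} $v$ and {\it length} $l$, if the following hold.
\begin{itemize}
\item[(S1)] $(\tp,\tilde E)$ is a $\delta$-extension of $(p,E)$, $\tp=p$ on $E\setminus D$, $\tp=v$ on $D$, and $|v-x(0)|<\delta$.
\item[(S2)] The points $v,\tp(v),\dots,\tp^{l-1}(v)$ are distinct and lie in $\tilde E\setminus E$, and $\tilde D=\{\tp^{l-1}(v)\}$.
\item[(S3)] Every lift $\gamma$ of $\tx$ under $\tp^l$ with $\gamma(0)=v$ satisfies $\dist(\gamma,x)<\delta$.
\end{itemize}
The successor is {\it regular} if these lifts also satisfy
\begin{itemize}
\item[(S4)] $\tp^l$ has no critical point on $\gamma([0,1])$, and $|\tp^i(\gamma(s))|>|x(s)|-\delta$ for $0\le i\le l$ and $0\le s\le1$.
\end{itemize}
In words, the old track is replaced by a nearby curve that is mapped onto the new track, and the images of the points of $D$ move with its endpoint.

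\begin{lemma}\label{trans}
Let $\Sigma_1$ be a $\delta$-successor of $\Sigma$. If $\delta'$ is small enough, then every $\delta'$-successor of $\Sigma_1$ is a $\delta$-successor of $\Sigma$ with the same starting point. It is regular if both successors are.
\end{lemma}
\begin{proof}
The two finite orbits in (S2) join up, by (S1). All inequalities are strict, so (S1) persists. Property (S3) follows from Lemma~\ref{stab}, and (S4) then follows by continuity on the compact head.
\end{proof}

All our perturbations have the following form. Let $(p,E,D,x)$ be a state with $\deg p=d$. For large $n$ put
\[
t=d^ng(1).
\]
Limits and the symbols $o$ and $O$ refer to $n\to\infty$. We shall choose a real polynomial $Q$ and, for each $\hp\in\cP$ of degree $d$ close to $p$, a real polynomial $q$ depending continuously on $\hp$. These will satisfy
\begin{equation}\label{form}
\begin{gathered}
\tp=\hp\,Q+q\in\cP,\qquad q=q'=0\text{ on }E\cup\{x(0)\},\\
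Q\to1\text{ and }q(z)/z^{d_0}\to0\text{ uniformly for }|z|\le e^{t/2}.
\end{gathered}
\end{equation}
Let $\tf$ be the inverse branch of $\tp$ from Lemma~\ref{branch}, and put
\[
r(s)=\tp^n(p(x(s))).
\]
We say that points $w\in\C\setminus[0,\infty)$ are {\it at level} $s$ if $\log|w|-\log r(s)$ is $o(t)$ when $g(s)\le\frac32g(1)$ and is $O(1)$ otherwise, uniformly in $s$.

\begin{lemma}\label{aim}
Assume \eqref{form}.
\begin{itemize}
\item[(a)] If $\hp\to p$, then $\log r(s)=d^n(g(s)+o(1))$ uniformly for $g(s)\le\frac32g(1)$. For points $w$ at level $s$ we have $\tf^n(w)/p(x(s))\to1$ uniformly.
\item[(b)] Let $w_0\in\C\setminus[0,\infty)$ depend continuously on $\hp$, with $|w_0|=r(0)$. Then we can choose $\hp\to p$ and $v\to x(0)$ so that
\[
\tp(v)=\tf^n(w_0),\quad \tp'=p'\text{ on }E,\quad \tp=p\text{ on }E\setminus D,\quad \tp=v\text{ on }D.
\]
\end{itemize}
\end{lemma}
\begin{proof}
(a) We have $\tp/p\to1$ uniformly on $(0,e^{t/2}]$, and $\tp(e^{t/2})>e^{2t}$. Hence $\tf/\varphi\to1$ uniformly on $(0,e^{2t}]$. By \eqref{contr} the errors under iteration form a geometric series, so $\tf^n/\varphi^n\to1$ there too. Also $G(\varphi^n(r))=d^{-n}(\log r+O(1))$ for $r\ge2$. Both assertions follow from these facts, \eqref{contr} and the identity $\tf^n(r(s))=p(x(s))$.

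(b) Put $a=x(0)$ and let $|v-a|\le1/n$. By Hermite interpolation there is a unique real polynomial $h$ of degree at most $4|E|$ such that, for $\hp=p+z^{d_0}h$, the product $\hp Q$ has the required values and derivatives on $E$ and has the value $p(a)$ at $a$. Since $Q\to1$, we have $\hp\to p$ uniformly in $v$.

By \eqref{contr}, $\tf^n(w_0)=p(a)+O(L^{-n})$. Now $\tp(a)=p(a)$ and $p'(a)\ne0$. So this point has a unique preimage under $\tp$ near $a$, at distance $O(L^{-n})$ from $a$. The preimage depends continuously on $v$, and Brouwer's fixed point theorem completes the proof.
\end{proof}

We shall use two consequences repeatedly. First, the points $v,\tf^n(w_0),\dots,\tf(w_0)$ are non-real, no two of them are equal or conjugate, and they leave every compact subset of $\C\setminus\R$. They can therefore be added to $E$, together with a bounded number of points far from $0$, provided that $\deg\tp/n\to\infty$.

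Second, let $w$ be a path from $w_0$ with $w(s)$ at level $s$, and let $\gamma$ be any lift of $w$ under $\tp^{n+1}$ from $v$. There are no critical points in $S$, so $\tp\circ\gamma=\tf^n\circ w$. The only lift of $p\circ x$ under $p$ from $x(0)$ is $x$. Thus Lemmas~\ref{stab} and~\ref{aim} give
\begin{equation}\label{follow}
\dist(\gamma,x)\to0.
\end{equation}
Moreover $\tp^{n+1}$ has no critical point on $\gamma([0,1])$, and $|\tp^i(\gamma(s))|\ge|x(s)|-o(1)$ for $0\le i\le n+1$ and $0\le s\le1$.

\section{Shortening a track}

\begin{lemma}\label{short}
For each $\delta>0$, every state has a short regular $\delta$-successor.
\end{lemma}
\begin{proof}
By enlarging the head, we may assume that the state is not short. Write
\[
g(1)/g(0)=\mu d^{\ell},\qquad \ell\in\{0,1,\dots\},\quad 1\le\mu<d.
\]
Take $0<\eps'\le\eps$ with $\mu(1+\eps')<d$. Let $b=e^{(1+\eps')t}$, let $N\sim e^{2\eps't}$ be an odd integer, and put
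\[
P(z)=\frac{(1+z/b)^N-1}{Nz/b},\qquad Q=P^{d-1},\qquad q=0.
\]
The zeros of $P$ are non-real, have negative real part and lie in $\{|z|\le2b\}$. Also $M(r,P)\le(1+r/b)^N$, so
\[
\log M(r,Q)\le dN(r/b)^\kappa/\kappa=o(1)r^\kappa.
\]
It follows that \eqref{form} holds, and that \eqref{ext} holds for large $n$ if $\hp\to p$. Apply Lemma~\ref{aim} with $w_0=-r(0)$, and put $\tx(s)=-r(s)$. For $y>0$,
\begin{equation}\label{valley}
\tp(-y)=\frac{\hp(-y)}{y^{d-1}}\left(\frac bN\Bigl(1-(1-y/b)^N\Bigr)\right)^{d-1}.
\end{equation}
The first factor is comparable with $y$ and has positive derivative for large $y$. The second is increasing. So $\tx$ is a track for $\tp$. By \eqref{follow} we obtain, for any $\delta'>0$ and large $n$, a regular $\delta'$-successor.

We now estimate its ratio. Let $\tilde d$, $\tilde G$ and $\tilde g$ belong to the new state. Then
\[
\frac{\tilde g(1)}{\tilde g(0)}=\tilde d^{\,\ell}\,\frac{\tilde G(B)}{\tilde G(A)},\quad\text{where } A=\tp^{\ell+1}(-r(0)),\quad B=\tp(-r(1)).
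\]
The original state is not short, so $r(0)=o(b/N)$ and $P(-r(0))\to1$. Since $P\ge1$ on $(0,\infty)$, this gives a lower bound for $A$, while \eqref{valley} gives an upper bound for $B$:
\[
\log A\ge dt/\mu-o(t),\qquad \log B\le t+(d-1)(1-\eps')t+o(t).
\]
We have $\tilde d=N(d-1)+1$, and the leading coefficient $\tilde c$ of $\tp$ satisfies $(\log\tilde c)/(\tilde d-1)=-\log b+o(1)$. All zeros of $\tp$ lie in $\{|z|\le2b\}$. Hence $\tilde G(y)=\log(y/b)+O(1)$ for $y\ge4b$.

If $B<A$, the new value of $\ell$ is smaller than the old one. Otherwise $\ell$ is unchanged for large $n$, and the new value of $\mu$ is
\begin{equation}\label{newmu}
\tilde\mu=\frac{\tilde G(B)}{\tilde G(A)}\le\mu\,\frac{d(1-\eps')-1}{d-\mu(1+\eps')}+o(1).
\end{equation}
This is bounded, whereas $\tilde d\to\infty$. So after one step we may assume that $d\ge4\mu/\eps$. From then on we take $\eps'=\eps$. Now \eqref{newmu} gives $\tilde\mu\le(1-\eps/2)\mu$, and the condition $d\ge4\mu/\eps$ persists.

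Thus after finitely many steps either the state is short or $\ell$ decreases. By induction on $\ell$ we reach a short state. Lemma~\ref{trans} allows us to keep each new state a regular $\delta$-successor of the original one.
\end{proof}

\section{Polynomials with prescribed behaviour in a lane}

In this section the state is short. Put
\[
T=\eps t,\quad R_1=e^{t+T},\quad b=e^{60T}R_1,\quad r_0=e^{t-2T}/100,\quad \alpha=\pi/32.
\]
Then $t-T\le d^ng(s)\le t$ for $0\le s\le1$. Consider the map
\[
z=i(u+\omega/u),\qquad |\arg u|<\alpha,
\]
in the following two cases:
\begin{itemize}
\item the {\it straight} case, with $\omega=0$ and $u_-=e^{t-2T}$;
\item the {\it bent} case, with $\omega=R_0^2e^{-2i\alpha}$ and $u_-=R_0^2/R_1$, where $e^{t-2T}\le R_0\le e^t$.
\end{itemize}
The map is injective, and we regard $u$ as a function of $z$. Its image lies within angle $\pi/8$ of the positive imaginary axis. In the bent case $|z|$ is comparable with $\max\{|u|,R_0^2/|u|\}$, and the image omits the ray
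\begin{equation}\label{slit}
\{ie^{-i\alpha}r:r\ge2R_0\}.
\end{equation}
As $u$ increases through positive values, $z$ moves inwards on one side of this ray and then outwards on the other.

For $1\le j\le4$, let $X_j$ be the image of $\{|\arg u|\le j\alpha/5,\ u_-/j\le|u|\le jb\}$. We call $X=X_1$ the {\it lane}, and put $X_0=X\cap\{|z|\le20R_1\}$.

\begin{lemma}\label{runge}
There is an absolute constant $C_0$ with the following property. If $h$ is holomorphic on $X_4$ with $|h|\le e^{O(t)}$, then for large $n$ there is a real polynomial $q_0$ of degree at most $e^{C_0T}$ such that
\[
|q_0-h|\le e^{-t^3/2}\text{ on }X,\qquad |q_0(z)|\le e^{-t^3/2}\text{ for }|z|\le r_0.
\]
\end{lemma}
\begin{proof}
Let $Y$ be the union of $X_2$, its reflection in $\R$, and $\{|z|\le2r_0\}$. Let $g_Y$ be the Green function of its complement with pole at $\infty$, extended by $0$. Then $g_Y\ge1$ on $\{|z|=20b\}$.

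Join a point of $X_4\setminus X_3$ to this circle by moving with $|u|$ constant to the nearer of the rays $\arg u=\pm4\alpha/5$, and then increasing $|u|$. In the metric $|dz|/|z|$ this curve has length $O(T)$, and its distance from $Y$ is bounded below, both with absolute constants. By Harnack's inequality, $g_Y\ge e^{-CT}$ on $X_4\setminus X_3$ with $C$ absolute. Put $N_0=\lceil t^3e^{CT}\rceil$.

Take a smooth cut-off function $\chi$, supported in $X_4$ and equal to $1$ on $X_3$, with $|\nabla\chi|\le1$. Extend $F=\chi h$ to $\C$ by zero and by reflection in $\R$. H\"ormander's theorem \cite[Theorem~4.4.2]{H}, with the subharmonic weight $2N_0g_Y$, gives a function $U$ with $\bar\partial U=\bar\partial F$ and
\[
\int_\C\frac{|U|^2e^{-2N_0g_Y}}{(1+|z|^2)^2}\le\int_\C|\bar\partial F|^2e^{-2N_0g_Y}\le e^{O(t)-2t^3}.
\]
So $F-U$ is a polynomial of degree at most $N_0$. In the interior of $Y$ the function $U$ is holomorphic and $g_Y=0$, so the mean value inequality gives the stated estimates. Finally, average $F-U$ with its reflection and take $C_0=C+1$.
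\end{proof}

A {\it model} is a holomorphic function $\Phi$ on $X_4$ such that $|\Phi|\le e^{O(t)}$ and
\[
\Phi=\pm(u/u_0)^k(1+o(1))\quad\text{for }|u|\ge R_1,\quad\text{where }0<u_0\le R_1.
\]
The next lemma realises a model. Part~(b) controls lifts even after they leave the lane.

\begin{lemma}\label{lane}
Let $\Phi$ be a model, and let $w_*\in X$ correspond to a real number $u_*\in[2u_-,R_1]$. There are $Q$ and $q$ as in \eqref{form}, with $Q$ independent of the lane and the model, such that $\deg\tp/n\to\infty$ and, if $\hp\to p$, \eqref{ext} holds for any $\delta>0$ and large $n$. Moreover:
\begin{itemize}
\item[(a)] $|\tp-\Phi|\le e^{-25mT}(1+|\Phi|)$ on $X_0$, and $\tp-\Phi$ has a multiple zero at $w_*$.
\item[(b)] There is a continuous increasing unbounded function $H$ with the following property. Let $w(y)$, $y\ge y_0>0$, be a path with $\tp(w(y))=y$ that starts at a point of $X$ with $8R_1\le|u|\le10R_1$ and $|\arg u|\le3\pi/(2k)$. Then $w$ avoids $[0,\infty)$ and
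\[
\log|w(y)|=\log H(y)+O(1)\quad\text{uniformly in }y.
\]
\end{itemize}
\end{lemma}
\begin{proof}
Put $N=\lceil e^{(C_0+130)T}\rceil$ and $N_1=\lceil e^{30mT}\rceil$, so that $N=o(N_1)$. Let
\[
W(z)=1+z^2/b^2,\qquad Z(z)=(1+(z/b)^m)^{N_1},\qquad Q=W^NZ.
\]
On $X$ we have $|W|^2\le1-|z|^2/(5b^2)$, and hence $|\hp W^N|\le e^{-t^3}$. For $|z|\le40R_1$ we have $\log Z=O(e^{-30mT})$.

Let $\log Z_1$ be the affine function of $\log u$ that agrees with $\log Z$ to first order at $w_*$. Then $Z_1=1+O(Te^{-30mT})$ on $X_4$. Apply Lemma~\ref{runge} to $h=\Phi/(z^{d_0}Z_1)$. Next add a real Hermite interpolant to $q_0$, so that $q_0$ has multiple zeros on $E\cup\{x(0)\}$ and $\hp W^N+z^{d_0}q_0-\Phi/Z_1$ has a multiple zero at $w_*$. This interpolant has bounded degree, depends continuously on $\hp$, and has coefficients of size at most $e^{O(t)-t^3/2}$. Put $q=z^{d_0}q_0Z$, so that
\[
\tp=(\hp W^N+z^{d_0}q_0)Z.
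\]
Then
\begin{equation}\label{onlane}
\tp=\bigl(\Phi/Z_1+O(e^{-t^2})\bigr)Z\quad\text{on }X,
\end{equation}
and (a) follows.

For the global properties, Bernstein's inequality gives
\begin{equation}\label{dom}
|q_0(z)|\le e^{-t^2}\max\{1,|z|/r_0\}^{\deg q_0}\le e^{-t^2}(1+|z|^2/b^2)^{N/2}.
\end{equation}
The second inequality holds for $|z|\le b$ because $Nr_0^2/(4b^2)\ge e^{C_0T}\log(b/r_0)$. It then holds for $|z|\ge b$ because $N/2\ge\deg q_0$.

Now $|W|^2\ge1+|z|^2/b^2$ if $|\arg z|\le\pi/8$ or $|z|\ge2b$. So $z^{d_0}q_0/(\hp W^N)\to0$ uniformly in a sector slightly larger than $S$, and also for $|z|\ge2b$. By Cauchy's estimate, $\tp\in\cP$. Also, all zeros of $\tp$ lie in $\{|z|\le2b\}$. For $r\ge1$, \eqref{dom} gives
\begin{equation}\label{upper}
M(r,\tp)\le(1+o(1))M(r,\hp)(1+r^2/b^2)^N(1+(r/b)^m)^{N_1}.
\end{equation}
Since $N_1b^{-\kappa}\to0$, the remaining parts of \eqref{form} and \eqref{ext} follow.

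To prove (b), let $X'$ be the part of $X$ where $R_1\le|u|\le b$ and $|\arg u|\le2\pi/k$. By \eqref{onlane}, there is a branch
\[
\log(\pm\tp)=k\log(u/u_0)+\log Z+o(1)\quad\text{on }X'.
\]
Here $(z/b)^m=(u/b)^m(1+o(1))$ has argument at most $\pi/4+o(1)$ in absolute value. So on the two sides $\arg u=\pm2\pi/k$ the imaginary part of this logarithm has absolute value at least $2\pi-o(1)$. We also have
\[
\psi(|u|/2)\le|\tp|\le\psi(2|u|)\text{ on }X',\quad\text{where }\psi(r)=(r/u_0)^k(1+(r/b)^m)^{N_1}.
\]
Along $w$, the imaginary part is constant and has absolute value at most $3\pi/2+o(1)$, while $|\tp|\ge\psi(4R_1)$. Thus $w$ can leave $X'$ only through $|u|=b$. For $y\le\psi(b/2)$ we may therefore take $H=\psi^{-1}$.

By \eqref{upper} and $N=o(N_1)$, we have $M(b/8,\tp)<\psi(b/2)$. So $|w(y)|>b/8$ for $y\ge\psi(b/2)$. The location of the zeros gives $|\tp(z)|\ge M(|z|/2,\tp)$ for $|z|\ge8b$. Hence we may take $H$ to be the inverse of $M(\cdot,\tp)$ for $y\ge M(8b,\tp)$. In the intervening range $b/8\le|w(y)|\le16b$, and any increasing interpolation will do.

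Finally, $(0,\infty)$ is itself a lift of $(0,\infty)$ and contains no critical point, so $w$ cannot meet it. Also $w$ avoids $0$, since $\tp(0)=0$.
\end{proof}

\section{Returning and folding}

\begin{lemma}\label{return}
For each $\delta>0$, every state has a $\delta$-successor whose track $\tx$ is positive and satisfies $\tx(1)<3$.
\end{lemma}
\begin{proof}
By Lemmas~\ref{trans} and~\ref{short}, we may assume that the state is short. Use the straight lane, any admissible $w_*$, and the model
\[
\Phi=2+(u/u_2)^k,\qquad u_2=e^{t+T/2}.
\]
On $X_0$ we have $|\Phi-2|\ge e^{-20mT}$, so $\tp-2=(u/u_2)^k(1+o(1))$. By Cauchy's estimate and the implicit function theorem, there is an arc with $\arg u=o(1)$ on which $\tp-2$ is positive. It meets each circle $\{|z|=r\}$, $2u_-\le r\le10R_1$, once. Along it $\tp$ increases and has no critical point.

Apply Lemma~\ref{aim}(b) with $w_0$ on this arc. While $r(s)\le9R_1$, let $\tx(s)$ be the value of $\tp$ at the point of the arc of modulus $r(s)$. By Lemma~\ref{lane}(b), we can continue $\tx$ as a positive track so that every lift $w$ of $\tx$ under $\tp$ from $w_0$ has $w(s)$ at level $s$. By \eqref{follow}, this gives a $\delta$-successor with $\tilde D=\{w_0\}$. Since $r(1)=o(u_2)$, we have $\tx(1)<3$.
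\end{proof}

Next we return part of the head while keeping its initial part far away. This creates a fold at a critical point.

\begin{lemma}\label{fold}
Let $(p,E,\emptyset,x)$ be a state with a positive track, and let $\delta>0$. There is a state $(p_2,E_2,\{c\},x_2)$ such that $(p_2,E_2)$ is a $\delta$-extension of $(p,E)$, $p_2=p$ on $E$, the point $c\notin E$ is a simple critical point of $p_2$, and $x_2$ is positive. There are also an integer $n'$, a point $v$, a number $s_c>1/4$ and a continuous function $\sigma$, which decreases strictly from $1$ to $0$ on $[0,s_c]$ and then increases strictly to $\infty$, with the following properties.
\begin{itemize}
\item[(a)] $x_2(\sigma(s))<5$ for $1/2\le s\le1$.
\item[(b)] $p_2^{n'}(v)=x_2(1)$, and every lift $\gamma$ of $x_2\circ\sigma$ under $p_2^{n'}$ from $v$ has $p_2^{n'-1}(\gamma(s_c))=c$.
\item[(c)] Call such a lift {\rm direct} if $p_2^{n'-1}\circ\gamma$ passes through $c$ at $s_c$ without turning back. All direct lifts agree on $[0,1]$ and satisfy $\dist(\gamma,x)<\delta$.
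\item[(d)] $p_2^{n'}$ has no critical point on $\gamma([0,1/4])$, and $|p_2^i(\gamma(1/4))|>x(1/4)-\delta$ for $0\le i\le n'$.
\end{itemize}
\end{lemma}
\begin{proof}
First pass to a short regular $\delta/2$-successor. For this state use the straight lane and the model
\[
\Phi=2+(u/u_2)^k+(u_1/u)^k,\qquad u_1=\exp(d^ng(3/8)),\quad u_2=e^{t+T/2}.
\]
Let $c=w_*$ be the critical point with $u_*=\sqrt{u_1u_2}$. Put $\lambda=(u_1/u_2)^{k/2}$, so that $\lambda\ge e^{-8mT}$. Then $\tp(c)=2+2\lambda$. By Lemma~\ref{lane}(a), and the maximum principle near $c$, we can write
\[
\tp=\tp(c)+4\lambda V^2,\qquad V=(1+o(1))\sinh\bigl(\tfrac k2\log(u/u_*)\bigr),
\]
on the part of $X_0$ where $|\arg u|\le\pi/k$.

As before, $V$ is real and increasing on an arc with $\arg u=o(1)$ that meets each relevant circle once. Apply Lemma~\ref{aim}(b) with $w_0$ on this arc, and let $w(s)$ be its point of modulus $r(s)$ while $r(s)\le9R_1$. The function $\tp(w(s))$ decreases until $w(s)=c$ and then increases. Continue it by Lemma~\ref{lane}(b), so that all continuations of $w$ are at level $s$. We write the resulting function as $x_2\circ\sigma$ and put $p_2=\tp$.

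For $1/2\le s\le1$ we have $u_1<r(s)<u_2$, which gives (a). Also $r(1/4)=o(u_1)$, so $s_c>1/4$ and $x_2(\sigma(1/4))\to\infty$. Let $v$ be the starting point of the first successor, and let $n'$ be its length plus $n+2$. Then (b) holds. Parts (c) and (d) follow for large $n$ from \eqref{follow}, the sentence after it, (S3), (S4) and Lemma~\ref{stab}.
\end{proof}

\section{Separating curves}

Let $\Gamma$ be a closed curve in $\widehat\C\setminus\{0\}$. We write $\ind_\Gamma(w)$ for the winding number of $1/\Gamma$ about $1/w$, with $\ind_\Gamma(0)=0$. This is locally constant on $\C\setminus\Gamma$.

\begin{lemma}\label{sep}
Let $(p,E)$ be a configuration. Let $y_0\ge2$, $a\ge3$, $R>a+1$, $0<\eta<1$ and $\delta>0$. There is a $\delta$-extension $(\tp,\tilde E)$ with $\tp=p$ on $E$, and a simple critical point $c_*\in\tilde E\setminus E$ with $\tp(c_*)=y_0$. There are also integers $n',n''$ and points $\zeta_0,\zeta_1$ within distance $\eta$ of $a$, with $\tp^{n''-1}(\zeta_0)=c_*$, such that the following hold.
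\begin{itemize}
\item[(a)] $|\tp^i(\zeta_1)|>a-1$ for $0\le i\le n''$, and $\tp^{n''+1}(\zeta_1)\in(a+1,\infty)$.
\item[(b)] Let $\gamma^\pm$ be any lifts of $[y_0,\infty)$ under $\tp^{n''}$ from $\zeta_0$ whose images under $\tp^{n''-1}$ leave $c_*$ in opposite directions. Then the closed curve $\Gamma$ through $\infty$ formed by $\gamma^\pm$ avoids $0$, $\zeta_1$ and the set
\[
K(\tp)=\{w:|w|\le R,\ |w-a|\ge\eta,\ |\tp^{n'}(w)|\ge5\}.
\]
Moreover $\ind_\Gamma(\zeta_1)\ne0$, and $\ind_\Gamma=0$ on $K(\tp)$.
\end{itemize}
\end{lemma}
\begin{proof}
Take a positive track $x$ with
\[
x(0)=a-\eta/2,\quad x(1/4)=a,\quad x(1/2)=a+\eta/2,\quad x(1)=R+1.
\]
Apply Lemma~\ref{fold} with a sufficiently small tolerance, and let $\gamma$ be the common restriction of the direct lifts to $[0,1]$. Then direct lifts avoid $0$ and $K(p_2)$. They also avoid $\gamma(0)$ for $s\ge1/4$, and they lie in $\{|w|>R\}$ for $s\ge1$. Fix $A>a$ with $p_2(-A)>a+1$.

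{\it Unfolding.}\;Let $(p_3,E_3,D_3,x_3)$ be a short regular $\delta'$-successor of $(p_2,E_2,\{c\},x_2)$, with starting point $v_3$ and length $l$. We perturb this state using a bent lane. Choose $R_0$ so that
\[
\log R_0=d^n(g(0)-o(1))\quad\text{and}\quad r(0)\ge3R_0.
\]
This can be done in advance: the error in Lemma~\ref{aim}(a) is bounded independently of $R_0$, because $Q$ and the bound \eqref{dom} are. In Lemma~\ref{aim}(b) take $w_0=ie^{-i\alpha}r(0)$, a point of the ray \eqref{slit}. Use the model
\[
\Phi=y_0-(U-1)^2,\qquad U=(u/u_*)^{k/2},\quad u_*=R_0^2\exp\bigl(-d^ng(\sigma(1/4))\bigr),
\]
and put $c_*=w_*$. On the part of $X_0$ where $|\arg u|\le2\pi/k$, Lemma~\ref{lane}(a) gives
\[
\tp=y_0-V^2,\qquad V=(1+o(1))(U-1).
\]

On the lifts $w^\pm$ of $[y_0,\infty)$ under $\tp$ from $c_*$, the function $V$ is purely imaginary. So until $|u|=9R_1$ they satisfy
\[
|\arg u|\le\pi/k+o(1),\qquad |u|\sim u_*(1+y-y_0)^{1/k}.
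\]
After that, Lemma~\ref{lane}(b) applies. We can therefore parametrise the ray by $s\in[1/4,\infty)$ so that $w^\pm(s)$ is at level $\sigma(s)$, the turn in the lane occurring at $s_c$.

Let $\tau$ be the path that follows real values of $u$ from $R_0^2e^{-t}$ to $u_*$, and then follows positive values of $V$ to $V=\sqrt{y_0+A}$. It starts at level $1$ and ends at level $\sigma(1/4)$, at a point where $\tp=-A$. Its image under $\tp$ meets $[y_0,\infty)$ only at the image of $c_*$. There $\tau$ crosses $w^+\cup w^-$ transversally.

{\it Pulling back to the fold.}\;Let $\Omega=\{w:\im w>0,\ R_0/2<|w|<2e^t\}$. The map $\tf^n$ sends $\Omega$ into a shrinking neighbourhood of $p_3(x_3([0,1]))$. By (S4), for large $n$ there is thus a holomorphic branch $\Theta$ of $\tp^{-(l+n+1)}$ on $\Omega$ with
\[
\Theta(w_0)=v_3=\tp(c).
\]
Let $\beta^\pm$ be any lifts of $w^\pm$ under $\tp^{l+n+1}$ from $\Theta(c_*)$. By Lemmas~\ref{aim} and~\ref{stab}, their limits as $n\to\infty$ are lifts of $x_3\circ\sigma$ under $p_3^l$. By (S4), each limit is the composition with $\sigma$ of a lift of $x_3$ from $v_3$. So for large $n$, (S3) gives
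\begin{equation}\label{betaclose}
\dist(\beta^\pm,x_2\circ\sigma)<2\delta'\quad\text{on }[1/4,\infty).
\end{equation}
Similarly, $\Theta(\tau)$ lies within spherical distance $2\delta'$ of $x_2([\sigma(1/4),1])$.

Fix $s_-<s_c<s_+$ close to $s_c$, independent of $\delta'$, with $\sigma(s_-)=\sigma(s_+)$. Close up $w^\pm|_{[s_-,s_+]}$ by a path in $\Omega$ at level $\sigma(s_-)$ that crosses the ray \eqref{slit} once. The crossing lies beyond $w_0$, so the closed curve winds once about $w_0$. Since $\Theta$ is injective, its image winds once about $\tp(c)$. The closing path is mapped close to $x_2(\sigma(s_-))\ne x_2(0)$. Hence
\begin{equation}\label{wind}
\text{the change of }\arg(\beta^\pm-\tp(c))\text{ on }[s_-,s_+]\text{ is close to }2\pi\text{ or }-2\pi
\end{equation}
when $\delta'$ is small.

{\it Pulling back through the fold.}\;Now let $\delta'\to0$, with $n$ correspondingly large, so that $\tp\to p_2$. By Lemma~\ref{fold}(d), there is a branch $\Theta'$ of $\tp^{-n'}$ near $x_2([\sigma(1/4),1])$ that converges to the branch defined by $\gamma|_{[0,1/4]}$. Let $\zeta_0$ and $\zeta_1$ be the images under $\Theta'\circ\Theta$ of $c_*$ and of the endpoint of $\tau$. Put $n''=n'+l+n+2$. Both points tend to $\gamma(1/4)$. Part (a) follows from Lemma~\ref{fold}(d), (S4), \eqref{contr} and the choice of $A$.

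For (b), take any sequence of choices of $\gamma^\pm$. By \eqref{betaclose} and Lemma~\ref{stab}, we may pass to a subsequence converging to lifts of $x_2\circ\sigma$ under $p_2^{n'}$ from $\gamma(1/4)$. Near $c$, the function $\tp-\tp(c)$ is the square of a local coordinate. By \eqref{wind}, the argument of this coordinate changes by nearly $\pm\pi$ between $s_-$ and $s_+$. So both limits are parts of direct lifts.

The limit of $\Gamma$ therefore runs along $\gamma|_{[1/4,1]}$, makes a loop in the disc $\{|w|>R\}\cup\{\infty\}$, and returns the same way. It has index $0$ on $K(p_2)$ and at $\gamma(0)$. All limit points of the sets $K(\tp)$ lie in $K(p_2)$. So eventually $\ind_\Gamma=0$ on $K(\tp)$ and at the initial point of $\Theta'(\Theta(\tau))$.

By comparing images under $\tp^{n''}$, we see that this last path meets $\Gamma$ only at $\zeta_0$, where it crosses once. Hence $\ind_\Gamma(\zeta_1)=\pm1$.
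\end{proof}

\section{Proofs of Theorems~\ref{main} and~\ref{extra}}

We construct a sequence of polynomials converging to $f$. The construction runs in cycles $j=1,2,\dots$, with $\kappa=1/(j+1)$ in the $j$th cycle. Each new polynomial can be taken arbitrarily close to its predecessor on any given disc. So whenever a property holds throughout a neighbourhood of the current polynomial, we make all later changes so small that it holds for $f$. We also take the tolerances to be summable.

At the start of cycle $j$ we have a state $(p,E,D,x_j)$ with a positive track, a number $a_j\ge j+2$ and an integer $\nu_j$. Initially $p(z)=z^{d_0}(1+z^2)$, $E=D=\emptyset$, $x_1(s)=2+s$, $a_1=3$ and $\nu_1=0$.

{\it Step 1.}\;Choose $R_j>a_j+1$ large and $\eta_j>0$ small, so that for $f$ close to $p$:
\begin{itemize}
\item[(i)] $|f^{\nu_j}(z)|<R_j$ for $|z|\le j$;
\item[(ii)] the set $Y_j=\{z:|z|\le j,\ |f^{\nu_j}(z)-a_j|\le\eta_j\}$ can be covered by discs of total diameter less than $2^{-j}$.
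\end{itemize}
Apply Lemma~\ref{sep} with $a_j,R_j,\eta_j$ and $y_0=x_j(0)$. Denote its data by $c_j$, $n_j'$, $n_j''$ and $K_j(\cdot)$. Put
\[
\nu_{j+1}=\nu_j+n_j''+1,\qquad a_{j+1}=\tp^{n_j''+1}(\zeta_1),
\]
and add $c_j$ to $D$.

Let $\Delta_j\subset\{|z-a_j|<\eta_j\}$ be a small closed disc about $\zeta_1$ that is disjoint from the finitely many curves in Lemma~\ref{sep}(b). For $f$ close to $\tp$, the set $f^{n_j''+1}(\Delta_j)$ contains a fixed neighbourhood of $a_{j+1}$. By taking $\eta_{j+1}$ small in the next cycle, we ensure that
\begin{itemize}
\item[(iii)] $f^{n_j''+1}(\Delta_j)\supset\Delta_{j+1}$, and $|f^i|>a_j-1$ on $\Delta_j$ for $0\le i\le n_j''$.
\end{itemize}

{\it Step 2.}\;Choose $\delta_j\in(0,1/100)$ as described below. Apply Lemma~\ref{return} with the parameter rescaled so that the head corresponds to $[0,j]$. This gives a $\delta_j$-successor, with starting point $v_j$, length $l_j$ and positive track $x_{j+1}$, such that
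\begin{equation}\label{back}
x_{j+1}(s)<3\quad\text{for }0\le s\le j.
\end{equation}
Write $l_{i,j}=l_i+\dots+l_{j-1}$. We require $\delta_j$ to be so small that the following hold for every path $\beta$ to $\infty$ from $v_j$ with $\dist(\beta,x_j)\le\delta_j$.
\begin{itemize}
\item[(iv)] If $j>1$, every lift of $\beta$ under $f^{l_{j-1}}$ from $v_{j-1}$ is within $\delta_{j-1}$ of $x_{j-1}$.
\item[(v)] For $i<j$, every lift of $\beta$ under $f^{l_{i,j}}$ from $v_i$ is within $1/j$ of one of finitely many fixed paths.
\item[(vi)] The set $f^{-n_j''}(\beta)\cup\{\infty\}$ contains a closed curve whose index is non-zero on $\Delta_j$ and zero on $K_j(f)$.
\end{itemize}
Here (iv) and (v) are possible by (S3) and Lemma~\ref{stab}. For (vi), note that (S1) will give $f'(c_j)=0$ and $f(c_j)=v_j$. Lift an initial part of $\beta$ near $c_j$ by the two opposite values of a continuous square root of $\beta-v_j$, and continue both lifts. Then lift them under $f^{n_j''-1}$ from a preimage of $c_j$ near $\zeta_0$. Now (vi) follows from Lemmas~\ref{stab} and~\ref{sep}(b).

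{\it Step 3.}\;If $\rho>0$, put $\rho_j=\rho j/(j+1)$. Multiply the polynomial by $(1+(z/b)^m)^N$, where $N=\lceil b^{\rho_j}\rceil$ and $b$ is large. Restore its values and derivatives on $E$ by interpolation, as in Lemma~\ref{aim}(b). The factor tends to $1$ locally uniformly as $b\to\infty$, and the logarithm of its maximum modulus is at most
\[
(m/\rho)N(r/b)^\rho=o(1)r^\rho.
\]
We retain for $f$ the inequality $\log M(b,f)>b^{\rho_j}/2$.

For every $\rho$, we end the cycle by choosing $r_j$ very large and requiring $f$ to be close to the current polynomial on $\{|z|\le r_j^j\}$. This gives Theorem~\ref{extra}(b). It also makes $f$ transcendental with unbounded minimum modulus, so the lifts used above exist.

By \eqref{ext}, the changes made in Steps 1 and 2 after cycle $j$ add at most $O(r^{1/(j+1)})$ to $\log M(r,\cdot)$, and the function reached at the end of that cycle is a polynomial. Together with Step~3, this shows that $f$ has order $\rho$.

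{\it Non-escaping paths.}\;By (S1) and (S2), we have $f^{l_j}(v_j)=v_{j+1}$ for all $j$. Fix $i$. For $J>i$, lift the path $x_J+v_J-x_J(0)$ under $f^{l_{i,J}}$ from $v_i$. By (iv), the image of this lift under $f^{l_{i,j}}$ is within $\delta_j$ of $x_j$ for $i\le j\le J$. By (v), the lifts form a totally bounded sequence. So a subsequence converges to a path $\Lambda_i$.

By \eqref{back}, on each compact parameter interval the lifts eventually stay in the component of some set $f^{-l_{i,j}}(\{|z|<4\})$ that contains $v_i$. This component is bounded. Thus $\Lambda_i$ is a path in $\C$ from $v_i$ to $\infty$, and
\[
\dist(f^{l_{i,j}}\circ\Lambda_i,x_j)\le\delta_j\quad\text{for }j\ge i.
\]
By \eqref{back} again, $|f^{l_{i,j}}(\Lambda_i(s))|<4$ for each $s$ and all large $j$. So $\Lambda_i$ does not meet $I(f)$. This proves Theorem~\ref{extra}(a).

{\it A point component.}\;By (iii) and compactness, there is a point $z_0$ with $f^{\nu_j}(z_0)\in\Delta_j$ for all $j$. Since $a_j\to\infty$, (iii) also shows that $z_0\in I(f)$. Let $C$ be the component of $I(f)$ that contains $z_0$.

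Apply (vi) with $\beta=\Lambda_j$. The resulting curve does not meet $I(f)$, whereas $f^{\nu_j}(C)$ is a connected subset of $I(f)$ that meets $\Delta_j$. Hence
\[
f^{\nu_j}(C)\cap K_j(f)=\emptyset\quad\text{for all }j.
\]
Let $z\in C$. For large $j$ we have $|z|\le j$, and $|f^{\nu_j+n_j'}(z)|\ge5$ because $z$ escapes. By (i) and the definition of $K_j(f)$, it follows that $|f^{\nu_j}(z)-a_j|<\eta_j$. So $z\in Y_j$ for all large $j$. By (ii), the set $C$ has linear measure zero. Since $C$ is connected, $C=\{z_0\}$.

Finally, $z_0\in J(f)$, since otherwise a neighbourhood of $z_0$ would lie in $I(f)$. Every iterated preimage of $z_0$ is also a point component of $I(f)$, because $f$ is not constant on any non-degenerate connected set. The point $z_0$ is not periodic, and $f$ omits no value, so the backward orbit of $z_0$ is infinite. It is therefore dense in $J(f)$. This completes the proof of Theorem~\ref{main}.\qed

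\end{document}
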